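\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\hq}{/\!\!/}
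\newcommand{\gl}{\mathrm{gl}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\End}{\mathrm{End}}

\begin{document}

\title[Quantum cohomology of Hamiltonian fibrations]{Seidel's representation and the quantum cohomology of Hamiltonian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P\to B$ be a Hamiltonian fibration with closed symplectic base and fibre $M$, whose monodromy $H_2(B;\Z)\to\pi_1(Ham(M))$ vanishes on torsion. We prove that the big quantum cohomology of $P$ is isomorphic to that of $B\times M$, after a change of the bulk parameter that begins with the logarithm of Seidel's representation. Neither positivity, nor semisimplicity, nor a finite-dimensional structure group is assumed. The result follows from a classification of genus zero cohomological field theories with a simply connected target space.
\end{abstract}

\maketitle

\section{Introduction}

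Throughout the paper $(M,\omega)$ is a closed, connected symplectic manifold.

\

Seidel's representation $\cS:\pi_1(Ham(M))\to QH(M)^\times$ counts holomorphic sections of Hamiltonian fibrations over $S^2$ \cite{Se,LMP,McD}. It is the first layer of a larger structure. Charette and Cornea \cite{CC} relate it to actions of the fundamental groupoid of $Ham(M)$ on the cobordism and Fukaya categories, and Savelyev \cite{Sav} extends it to higher homotopy groups. Sections over arbitrary families of nodal spheres govern the quantum cohomology of every Hamiltonian fibration. Our aim is to determine these general section counts. We find that they differ from those of a trivial fibration only by a change of coordinates, whose first term is $\log\cS$.

\

To take logarithms, fix an embedding of the universal Novikov field $\Lambda$ over $\Q$ into $\C$. One exists because $\Lambda$ has the cardinality of the continuum. If $M$ is monotone, one may instead set the Novikov variable equal to $1$. Then $A=H^*(M;\C)$ is a Frobenius algebra, with quantum product $*$ and Poincar\'e pairing $\eta$.

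Let $P\to X$ be a Hamiltonian fibration with fibre $M$. Denote by $\fM_n(X)$ the stack of \emph{continuous} maps from $n$-pointed nodal curves of genus zero to $X$. Counting holomorphic sections of the pull-back of $P$ gives classes
$$\Omega^P_n(a_1,\dots,a_n)\in H^*(\fM_n(X);\C),\qquad a_i\in H^*(P;\C).$$
Their part of degree zero encodes $*$ and the composition $\pi_2(X)\to\pi_1(Ham(M))\to A^\times$, which we also call $\cS$. We write $\Omega^M$ for the classes of the trivial fibration.

\begin{mainthm}\label{thm:main}
Let $X$ be a finite, simply connected complex with $\pi_2(X)$ torsion free, and let $P\to X$ be a Hamiltonian fibration with fibre $M$.
\begin{itemize}
\item[i.] There is a graded $H^*(X)$-linear isometry $H^*(P;\C)\cong H^*(X)\otimes A$ for the fibrewise Poincar\'e pairing, which is the identity over the base point.
\item[ii.] Fix such an isometry and a homomorphism $\log\cS:\pi_2(X)\to A^{ev}$ with exponential $\cS$. There are unique even elements
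$$\sigma\in\rH^*(X)\otimes A,\qquad r(z)\in\rH^*(X)\otimes\End(A)[[z]],\qquad r(z)+r^*(-z)=0,$$
such that the component of $\sigma$ in $H^2(X)\otimes A$ is $-\log\cS$ and
\begin{equation}\label{eq:main}
T_\sigma\,\Omega^P=e^{r}\cdot\Omega^M .
\end{equation}
\end{itemize}
\end{mainthm}

In this formula $T_\sigma$ is the bulk deformation by $\sigma$, and $e^r$ acts as an element of Givental's group. Both are universal expressions in $\psi$-classes and boundary strata, described in \S\ref{subsec:theories}. One can read (\ref{eq:main}) as a nonlinear version of the quantum Riemann--Roch theorem \cite{CG}. The fibration replaces a vector bundle, and $(\sigma,r)$ replaces its Chern character.

\

Now let the base $B$ be closed, connected and symplectic. We weight a curve in $P$ by $Q^\beta q^{u}$, where $\beta$ is its class in $B$, $u$ is its pairing with the coupling class, and $q$ is the variable of $\Lambda$. The big quantum cohomology $QH(P)_\tau$ is then an algebra over $\C[[Q,\tau]]$.

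\begin{maincor}\label{cor:main}
Let $P\to B$ be a Hamiltonian fibration with fibre $M$ whose monodromy $H_2(B;\Z)\to\pi_1(Ham(M))$ vanishes on torsion. There is a class $\sigma\in H^*(P;\C)$ such that the quantum product at $\sigma+\tau$ converges coefficientwise in $Q$ and $\tau$. There is an invertible formal change of variables $\varphi$ over $\C[[Q]]$, with $\varphi(0)\equiv0$ modulo $Q$, whose differential is an isomorphism of algebras
$$QH(B\times M)_\tau\ \cong\ QH(P)_{\sigma+\varphi(\tau)} .$$
It is covered by an isomorphism of the quantum connections in the $\tau$-directions, preserving the pairings. In particular, $QH(B)\otimes QH(M)$ is a bulk deformation of $QH(P)$.
\end{maincor}

The hypothesis holds if $H_2(B;\Z)$ is torsion free. It also holds if the structure group reduces to a connected group with torsion free fundamental group, such as a torus or $U(k)$.

For trivial fibrations one has the product formula of Behrend \cite{Beh} and Hirschi--Swaminathan \cite{HS}. Decomposition and mirror theorems are known for toric bundles \cite{Bro,CGT}, projective bundles \cite{IK} and flag bundles \cite{CFK}. The closest of these to Corollary \ref{cor:main} is the theorem of Iritani and Koto \cite{IK}. All of them use an algebraic structure group and a special fibre. For the structure group $Ham(M)$, McDuff \cite{McD} studied the base $S^2$, and Hyvrier \cite{Hy} expressed certain invariants of $P$ through section counts under a semipositivity assumption. Point i of the theorem is the cohomological splitting asked for by Lalonde and McDuff \cite{LM}; see \cite{AMS,BPX} for other results on that question. Here it is a preliminary step.

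\begin{rem}
Formula (\ref{eq:main}) forces $\cS$ to be trivial on torsion, so some condition on torsion is needed. We treat genus zero only, and we do not discuss the $z$-direction of the quantum connection.
\end{rem}

The paper is organized as follows. In \S\ref{sec:ingred} we define the terms of (\ref{eq:main}) and isolate the few axioms satisfied by $\Omega^P$. The proof, in \S\ref{sec:proof}, uses only these axioms. It proceeds degree by degree, so its core is a classification of first order deformations.

The main new point is in \S\ref{subsec:based}. Nodal discs mapping to $X$ form a double loop space. Pinching a circle near the boundary trivializes the rotation of the disc, and we show that this forces the double delooping to be rationally a product of Eilenberg--MacLane spaces. The problem can thus be transferred from $X$ to an \emph{abelian} target, where in \S\ref{subsec:linear} it becomes a difference equation. The theorem and the corollary are deduced in \S\ref{subsec:proof} and \S\ref{subsec:cor}. Examples are in \S\ref{sec:examples}.

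Several ideas come from elsewhere. That nodes trivialize rotations underlies Teleman's classification \cite{Te1} and Drummond-Cole's theorem \cite{DC}. The relevance of double loop structures to Seidel's map is Teleman's insight \cite{Te2}. Our difference equation is a linear analogue of the one satisfied by shift operators \cite{Ir}. We also use arguments of Atiyah--Bott \cite{AB}, de Jong \cite{dJ} and Lalonde--McDuff \cite{LM}, credited where they occur.

\section{The ingredients in formula (\ref{eq:main}).}\label{sec:ingred}

Coefficients are in $\C$ unless indicated otherwise, and $H^*=\prod_dH^d$. Koszul signs are suppressed.

\subsection{The spaces in the formula}

\subsubsection{Families of curves.}
A \emph{curve} is a connected nodal curve $C$ of genus zero with $n\geq1$ distinct smooth marked points $p_i$. It need not be stable. We write $\Sigma\subset C$ for the set of nodes and marked points, and $C^\circ=C\setminus\Sigma$. Curves form a smooth Artin stack $\fM_n$.

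A \emph{family} $C\to S$ over a compact metrizable space is locally the pull-back of an analytic family by a continuous map. Adding a continuous map $f:C\to X$ defines the topological stack $\fM_n(X)$. We identify such stacks with their homotopy types \cite{No}, and fibre products over $X$ or $BS^1$ are homotopy fibre products. A cohomology class of the stack is thus a characteristic class of families, with values in \v{C}ech cohomology. We call $S'\to S$ a \emph{cover} if it is injective on cohomology. Identities may be checked on a cover.

Let $\psi_i$ be the first Chern class of the cotangent line at $p_i$, and let $\pi:\fC_n\to\fM_n$ be the universal curve. A point $p\in C$ determines an $(n+1)$-pointed curve $C[p]$. If $p\in\Sigma$, it is obtained by inserting a sphere with three special points, on which $f$ is constant. We regard classes on $\fM_{n+1}(X)$ as classes on $\fC_n(X)$ in this way. In particular $\psi=\psi_{n+1}$ is the first Chern class of $\omega_C(\sum p_i)$.

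Let $\gl$ be the map to $\fM_n$ from the stack of curves with a chosen node. Its normal bundle has Euler class $-\psi'-\psi''$, where $\psi',\psi''$ refer to the two branches. Both $\pi$ and $\gl$ are proper maps of smooth stacks, so they have Gysin maps after any base change \cite{FM}.

For a node $\nu$, let $C_\nu$ be the side of $\nu$ not containing $p_1$. If $\xi\in H^2(C;\Z)$ has total degree $d$ and degree $d_\nu$ on $C_\nu$, then on the total space of a family
\begin{equation}\label{eq:divisor}
\xi=\pi^*\big(\xi(p_1)+d\psi_1\big)+d[p_1]-\sum_\nu d_\nu[C_\nu].
\end{equation}
Indeed, $\xi-d[p_1]+\sum d_\nu[C_\nu]$ has degree zero on every component, so it comes from $S$, and we can restrict it to $p_1$.

We will put various other structures on curves. Each of them extends from a nodal curve to its nearby smoothings, uniquely up to contractible choice, by means of the map collapsing the vanishing cycles. So the locus of curves with exactly $j$ nodes has a tubular neighbourhood given by plumbing, and the Thom isomorphism applies. Filtering by $j$ gives the following principle.
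\begin{itemize}
\item[(F)] A map of such stacks over $\fM_n$ which is a homology equivalence over each fixed curve is a homology equivalence.
\end{itemize}

\subsubsection{Polarizations.}
A \emph{polarization} of a family assigns a positive integer to each component of each fibre, so that the integers add up when a node is smoothed. It determines the fibrewise very ample line bundle $\mathcal O(dp_1-\sum d_\nu C_\nu)$ with these degrees. Hence a polarized family is pulled back from the smooth variety $V_N$ of curves embedded in $\C P^N$, for $N$ large. Not every family has a polarization, but there are enough polarized families.

\begin{lem}\label{lem:pol}
For any stack over $\fM_n$, polarized families span the homology. A characteristic class of polarized families that does not depend on the polarization extends uniquely to all families.
\end{lem}

\begin{proof}
It suffices to treat curves with at most $k$ nodes, for each $k$. Polarizations form a sheaf of sets on $\fM_n$. Both claims follow by transfer once the sheaf of $\Q$-vector spaces that it generates has a global section with sum of coefficients $1$.

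Record a polarization of a curve with dual tree $T$ as a monomial in variables $t_v$ indexed by the vertices. We need polynomials $p_T$, invariant under automorphisms and divisible by $m_T=\prod_vt_v$, such that
$$p_T|_{t_v=t_w}=p_{T/e}\quad\text{for each edge } e=vw,$$
and such that $p_T(1)=1$ for the tree with one vertex. For that tree take $t^{N}$, with $N$ very large.

Suppose that the $p_{T/e}$ are constructed and are divisible by $m_{T/e}^{2l}$. The forms $u_e=t_v-t_w$ are part of a coordinate system of $R=\Q[t_v]$. The $p_{T/e}$ agree on the intersections of the hyperplanes $u_e=0$, so they glue to an element of $R/(\prod u_e)$. Its image under the injection $R/(\prod u_e)\to\prod R/(u_e)$ is divisible by $m_T^l$. By the Artin--Rees lemma it has a representative divisible by $m_T^{l-c}$, with $c$ depending only on $T$. Average this representative over the automorphisms of $T$. There are finitely many trees, so all exponents stay positive if $N$ is large.
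\end{proof}

\subsection{The theories in the formula}\label{subsec:theories}
Let $X$ be a finite simply connected complex with base point $x_0$. For the moment $A$ is any finite-dimensional super vector space with a nondegenerate even symmetric form $\eta$ and a vector $1$.

\subsubsection{The axioms.}

\begin{dfn}
A \emph{theory over $X$} is a system of even classes $\Omega_n\in H^*(\fM_n(X))\otimes(A^*)^{\otimes n}$, $n\geq1$, with the following properties.
\begin{itemize}
\item[(T1)] $\Omega_n$ is invariant under permutations.
\item[(T2)] On curves glued from two pieces, $\Omega$ is the product of the classes of the pieces, with $\eta^{-1}$ inserted at the node.
\item[(T3)] $\Omega_{n+1}(a_1,\dots,a_n,1)=\pi^*\Omega_n(a_1,\dots,a_n)$ on $\fC_n(X)$.
\item[(T4)] $\Omega_2=\eta$ on a single constant map from a smooth sphere.
\end{itemize}
\end{dfn}

We allow insertions from $H^*(X)\otimes A$ by pulling back along $f(p_i)$. Constant maps from smooth two-pointed spheres are parametrized by $X\times BS^1$. Gluing two copies of this family and smoothing the node gives the same family back. So $\Omega_2$ is an idempotent there, and (T4) holds on the whole family.

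The components of $\fM_n(X)$ are indexed by $\gamma\in\pi_2(X)$. The axioms show that the part of degree zero of $\Omega$ is $\eta(\cS(\gamma)*a_1*\dots*a_n,1)$, for a Frobenius product $*$ on $A$ and a homomorphism $\cS$ to the even units of $A$.

\subsubsection{The operation $e^r$.}
Let $r(z)$ be as in Theorem \ref{thm:main}. With $\mathbf a=(a_1,\dots,a_n)$, put
\begin{equation}\label{eq:r}
\begin{aligned}
(r\cdot\Omega)_n(\mathbf a)={}&\sum_i\Omega_n(\dots,r(\psi_i)a_i,\dots)-\pi_*\Omega_{n+1}\big(\mathbf a,\psi\, r(\psi)1\big)\\
&-\gl_*(\Omega\otimes\Omega)\Big(\mathbf a,\ \frac{r(\psi')\otimes 1+1\otimes r(\psi'')}{\psi'+\psi''}\,\eta^{-1}\Big).
\end{aligned}
\end{equation}
This is Givental's vector field. It is tangent to the axioms by the usual computation (see \cite[\S2]{PPZ} and \cite{Te1}), in which stability plays no role. For (T2), the self-intersection of the node in the last term supplies the two missing terms of the first sum. For (T3) one uses $\psi_i^k=\pi^*\psi_i^k+[p_i]\pi^*\psi_i^{k-1}$. The corrections at the marked points cancel against the new nodes, the two corrections at an old node cancel each other, and the correction in the middle term cancels the insertion $r(\psi_{n+1})1$.

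Give $z$ degree two. A term of $r$ of degree $d$ raises the cohomological degree by $d$, and $d\geq2$. So the flow of (\ref{eq:r}) is polynomial in each degree. Its time-one map is $\Omega\mapsto e^r\cdot\Omega$.

\subsubsection{The operation $T_\sigma$.}
For $\sigma\in H^*(X)\otimes A$ put $\partial_\sigma\Omega_n(\mathbf a)=\pi_*\Omega_{n+1}(\mathbf a,\sigma)$. These vector fields commute and are tangent to (T1)--(T3). For even $\sigma$ the formal flow is
$$T_{t\sigma}\Omega_n(\mathbf a)=\sum_{k\geq0}\frac{t^k}{k!}\,\pi_*\cdots\pi_*\,\Omega_{n+k}(\mathbf a,\sigma,\dots,\sigma).$$

\begin{lem}\label{lem:conv}
If $\sigma\in\rH^*(X)\otimes A$, the value of this series on any homology class is an entire function of $t$. Thus $T_\sigma\Omega$ is a theory. Its homomorphism is $\cS\cdot\exp(\sigma_2)$, where $\sigma_2$ is the component of $\sigma$ in $H^2(X)\otimes A$.
\end{lem}

\begin{proof}
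Components in $H^{>2}(X)\otimes A$ raise the degree and contribute polynomially. So we may assume $\sigma=\sum_\alpha x_\alpha\otimes b_\alpha$ with $x_\alpha\in H^2(X)$. Let $\Theta=T_{t\sigma+s}\Omega$, where $s\in A$ is another formal parameter. Substituting (\ref{eq:divisor}) for each $f^*x_\alpha$ and using (T2), we get
$$\partial_t\Theta_n(\mathbf a)=\sum_\alpha\Big[d_\alpha\Theta_n(b_\alpha\star a_1,a_2,\dots)+\big(x_\alpha(p_1)+d_\alpha\psi_1\big)\partial_{b_\alpha}\Theta_n(\mathbf a)-\gl_*\big(d_{\alpha,\nu}\,\Theta\otimes\partial_{b_\alpha}\Theta\big)(\mathbf a,\eta^{-1})\Big].$$
Here $\partial_{b_\alpha}$ is a derivative in $s$, and $\star$ is the product defined by $\Theta_3$ on constant maps. Since the $x_\alpha$ are nilpotent, each coefficient of $\star$ in $s$ is polynomial in $t$. In degree zero and at $s=0$, $\star$ equals $*$.

Evaluate on a homology class of degree $j$ and take the coefficient of a monomial in $s$. The last two terms involve only degrees at most $j-2$. By induction on $j$, and then on the degree of the monomial, our coefficient satisfies a linear differential equation with constant coefficients and entire right-hand side. Hence it is entire. The case $j=0$ gives the last claim.
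\end{proof}

\subsubsection{The classes $\Omega^P$.}\label{subsubsec:geom}
The construction is a relative form of those in \cite{AMS,HS}, and the verification of the axioms follows Behrend \cite{Beh}.

\

\noindent\underline{A. Relative virtual classes.}
Let $N\to N_0$ be a submersion of almost complex manifolds with complex linear differential, and let $V\to\fM_n$ be a smooth chart. Let $Y$ be a locally compact, finite-dimensional space parametrizing pairs $(v,g)$, where $v\in V$ and $g:C_v\to N_0$ is holomorphic. Denote by $Sec(Y)\to Y$ the space of holomorphic lifts of $g$ to $N$.

The analytic input is the following theorem \cite[Theorems 3.5, 3.6]{Sw}, \cite[\S2.2]{HS}: for any almost complex target, the pairs consisting of $v\in V$ and a regular holomorphic map from $C_v$ form a fibrewise smooth manifold over $V$, which represents the corresponding moduli functor. It follows that $Sec(Y)\to Y$ is a topological submersion wherever the vertical linearized operator is onto. Indeed, finitely many inhomogeneous terms make $g$ regular. By Gromov's graph construction these only change the targets, and then the implicit function theorem with parameters applies.

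Given a relatively compact open $U\subset Sec(Y)$, add a finite-dimensional complex space $E$ of vertical inhomogeneous terms which makes the vertical operator onto near $\overline U$. The thickened space is a topological submersion over $Y$, with the complex orientation. Its relative fundamental class times the Thom class of $E$ is a bivariant class \cite{FM} for $U\to Y$, the \emph{virtual class}. Two choices of $E$ are compared through their sum. The following properties are seen by using the same inhomogeneous terms on both sides.
\begin{itemize}
\item[(V1)] The class commutes with base change in $Y$.
\item[(V2)] It is compatible with composition of submersions, in particular with $N\to N_0\to pt$.
\item[(V3)] For a glued curve it is the Gysin pull-back, by the fibrewise diagonal, of the product of the classes of the pieces.
\item[(V4)] If $C'\to C$ contracts some components and $g$ factors through $C$, then the lifts constant on these components form an open subset, whose class is that of the lifts from $C$.
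\end{itemize}

Let now $\cM$ be a compact moduli space of stable maps. Choose a submersion $V\to\fM_n$ and a class $\chi\in H^*_c(\cM\times_{\fM_n}V)$ with integral $1$ along the fibres over $\cM$. To integrate against the virtual class of $\cM$, we pull back to $\cM\times_{\fM_n}V$ and multiply by $\chi$. Two choices are compared on $V\times_{\fM_n}V'$, using $\chi\chi'$.

A choice exists when the source curves are polarized. Take $V=V_N$. The tuples of $N+1$ sections that embed a given curve form the complement of a subset of large codimension in a vector space. So they carry such a class, which we push forward to $V_N$. For a closed symplectic target this procedure is the Borel construction on the global chart of \cite{AMS,HS}, and it gives the Gromov--Witten invariants defined there.

\

\noindent\underline{B. Stable sections.}
Thicken $X$ to a manifold over which $P$ is smooth. Choose a Hamiltonian connection and compatible almost complex structures on the fibres. A \emph{presentation} of a polarized family $(C\to S,f)$, with $S$ finite-dimensional, consists of a fibrewise holomorphic map $g:C\to N_0$ and a smooth map $h:N_0\to X$ with $hg\simeq f$. One exists: embed $C$ in $\C^m\times\C P^N$ and take a neighbourhood as $N_0$. The connection makes $N=h^*P\to N_0$ a submersion as above.

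Let $\fM_n'$ be the stack of contractions $C'\to C$ of curves. The source map to $\fM_n$ is \'etale. The target map is a flat map of smooth stacks, so $S\times_{\fM_n}\fM'_n\to S$ has an orientation class. Let $\cM$ be the space of stable lifts $C'\to N$ of $C'\to C_s\to N_0$, with a fixed value $u$ of the coupling class. It is compact by Gromov's theorem. Its source curves are polarized by combining the polarization of $C$, a rational approximation of the coupling class, and $\omega_{C'}(\sum p_i)$.

Compose the virtual class of $\cM$ over $S\times_{\fM_n}\fM'_n$ with the orientation class, push $\prod ev_i^*a_i$ forward to $S$, and sum with weights $q^u$. This defines $\Omega^P_n(a_1,\dots,a_n)$. Two presentations, one of which is an embedding, are joined by a presentation over $S\times[0,1]$ in a neighbourhood of $C\times[0,1]\subset N_0\times N_0'\times\C$. So by (V1) we have a characteristic class. It does not depend on the polarization, and Lemma \ref{lem:pol} extends it to $\fM_n(X)$.

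\

\noindent\underline{C. Properties.}
Axiom (T1) is clear. Gluing contractions of two curves $C_1,C_2$ gives a finite birational map onto the stack of contractions to $C_1\cup C_2$. Together with (V1) and (V3), this proves (T2), with the fibrewise diagonal of $P$ in place of $\eta^{-1}$. The space of stable sections over the family $C[p]$ is the universal source curve over $\cM$. The universal contraction $C'\to C$ over $\fM'_n$ is proper and birational, so (V1) and (V4) give (T3). For a constant map from a three-pointed sphere we recover the three-point invariants of $M$, whence (T4). The homomorphism $\cS$ is Seidel's by definition.

Finally, let $h:B\to X$ be a map from a closed symplectic manifold, and write $P$ also for $h^*P$. A stable map to $P$ is the same as a stable map to $B$ together with a stable section over it. By (V4) and (V1), the virtual class of maps $C'\to C\to B$ is the flat pull-back of that of stable maps $C\to B$. So (V2) gives, for the projection $\mathrm{pr}$ between the moduli spaces,
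\begin{equation}\label{eq:product}
\sum_{\tilde\beta\mapsto\beta}q^{u(\tilde\beta)}\,\mathrm{pr}_*\Big(\prod ev_i^*a_i\cap[\Mbar_{0,n}(P,\tilde\beta)]^{\vir}\Big)=\Omega^P_n(a_1,\dots,a_n)\cap[\Mbar_{0,n}(B,\beta)]^{\vir}.
\end{equation}
The splitting and forgetful properties of $[\Mbar_{0,n}(B,\beta)]^{\vir}$ follow in the same way from (V1), (V3) and (V4); see also \cite{Hir}.

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}.}\label{sec:proof}

\subsection{Curves with based nodes}\label{subsec:based}
In this subsection $X$ is any simply connected pointed complex, not necessarily finite. A node or marked point is \emph{based} if $f=x_0$ near it in the total space of the family. It is \emph{free} if no condition is imposed. A marked point is \emph{framed} if its tangent line is trivialized. Let $\fB_n(X)$ be the stack in which all nodes and marked points are based.

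More generally, let $Z$ be a pointed $SO(2)$-space. A \emph{$Z$-structure} on a curve is a compactly supported section, over $C^\circ$, of the bundle with fibre $Z$ associated to the tangent circle bundle. This defines $\fB_n(Z)$. We may replace $Z$ by $Z\wedge ESO(2)_+$ without changing this homotopy type.

\subsubsection{Passing to an abelian target.}
We consider topological abelian groups
$$K=K(\Pi,2)\times\prod_{m\geq3}K(\Pi_m,m),$$
where the $\Pi_m$ are $\Q$-vector spaces. Cohomology classes are determined by their restrictions to finitely generated subgroups of the homotopy groups. On such a subgroup, $H^*(K)$ is freely generated by coordinates $x$. The corresponding coordinates $y$ on $\Omega^2K$ have degree lower by two. Those of degree zero are the linear functions on $\pi_0(\Omega^2K)=\Pi$. A polynomial vanishing on a lattice is zero, so
\begin{equation}\label{eq:dense}
H^*(K)[\psi]\to H^*(\Omega^2K)[\psi],\quad x\mapsto-\psi y,\qquad\text{is injective.}
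\end{equation}

Let $Y(Z)$ be the stack of nodal Riemann surfaces of genus zero with one analytically parametrized boundary circle and a $Z$-structure, trivial near the boundary. The standard disc gives a map $\Omega^2Z\to Y(Z)$.

\begin{prop}\label{prop:abelian}
Let $Z$ be a simply connected pointed $SO(2)$-complex, free away from the base point. There are a group $K$ as above with $\Pi=\pi_2(Z)$, an invariant pointed map $\theta:Z\to K$, and maps $\rho:H_*(\fB_n(K))\to H_*(\fB_n(Z))$ with the following properties.
\begin{itemize}
\item[i.] $\rho\,\theta_*=\mathrm{id}$. The maps $\rho$ take points to points and commute with permutations and with gluing at marked points.
\item[ii.] For $m\geq3$, the kernel of $\theta_*$ on $\pi_m(Z)$ maps to torsion in $\pi_{m-2}(Y(Z))$.
\end{itemize}
\end{prop}

\begin{proof}
Gluing nodal discs into the holes of a disc makes $Y=Y(Z)$ an algebra over the framed little discs operad $\mathcal D$, and $\Omega^2Z\to Y$ is a map of algebras. It is onto on $\pi_0$, since nodes can be smoothed. It is injective on $\pi_0$, since a $Z$-structure has a class in $H_2(Z/SO(2);\Z)=\pi_2(Z)$. So $Y$ is grouplike.

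By \cite[Theorem 3.1]{SW}, $\Omega^2$ is an equivalence from simply connected pointed $SO(2)$-spaces to grouplike $\mathcal D$-algebras. Thus $Y\simeq\Omega^2W$, and $\Omega^2Z\to Y$ comes from an equivariant map $Z\to W$. Put $\Pi_m=\pi_m(W)\otimes\Q$.

Cap off an element of $Y$ with a disc, and attach the centre of the cap, by a node, to the centre of the standard disc. This self-map of $Y$ is homotopic to the identity, by plumbing. It factors through the homotopy quotient $Y\hq SO(2)$. So $H_*(Y)$ injects into $H_*(Y\hq SO(2))$. As $Y$ is a grouplike $H$-space, it follows that on every component
\begin{equation}\label{eq:hurewicz}
\Pi_m=\pi_{m-2}(Y)\otimes\Q\longrightarrow H_{m-2}(Y\hq SO(2);\Q)\quad\text{is injective.}
\end{equation}

We construct classes $\theta_m\in H^m(W\hq SO(2),BS^1;\Pi_m)$ inducing the canonical map on $\pi_m(W)$. The class $\theta_2$, with coefficients in $\Pi$, exists because $W\hq SO(2)\to BS^1$ has a section. Suppose the $\theta_j$, $j<m$, are found. They identify the $(m-1)$-st stage of the fibrewise Postnikov tower with $BS^1\times K_{<m}$, rationally and on $\pi_2$. The obstruction to $\theta_m$ is the rational $k$-invariant, a class $k(x,\psi)$ with $k(0,\psi)=0$.

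The space $Y\hq SO(2)$ parametrizes complex lines $L$ together with a compactly supported section, over $L$, of the associated $W$-bundle. Taking sections, we obtain a tower for it with stage $BS^1\times\Omega^2K_{<m}$. The next $k$-invariant of this tower is the integral of $k$ along $L$. On $L$ we have $x=y[0]$, where the Thom class satisfies $[0]^2=-\psi[0]$. So the integral is
$$\frac{k(-\psi y,\psi)}{-\psi}.$$
By (\ref{eq:hurewicz}), the fundamental class of the fibre $K(\Pi_m,m-2)$ extends over the next stage. Hence this expression vanishes on all components, and $k=0$ by (\ref{eq:dense}).

We obtain a map $W\to K$, homotopy invariant under $SO(2)$, which is bijective on $\pi_2$ and is the rationalization on higher homotopy groups. Let $\theta$ be its composition with $Z\to W$. Point ii holds by construction. Over a fixed curve, $\fB_n(W)\to\fB_n(K)$ is bijective on components and is a rational equivalence of these nilpotent spaces. By (F) it is a homology equivalence.

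Let $\mathcal E_n(k)$ be the stack of curves with $k$ disjoint holomorphically embedded discs in $C^\circ$. This is a right $\mathcal D$-module. Nonabelian Poincar\'e duality \cite{Sal}, \cite[Theorem 5.5.6.6]{Lu} says that, for a surface and a simply connected target, the bar construction on embedded discs labelled by the double loop space is equivalent to the space of compactly supported sections. With (F), it gives homology equivalences
$$B(\mathcal E_n,\mathcal D,\Omega^2Z)\to\fB_n(Z),\qquad B(\mathcal E_n,\mathcal D,Y)\simeq B(\mathcal E_n,\mathcal D,\Omega^2W)\to\fB_n(W).$$
The first of these extends to a map $B(\mathcal E_n,\mathcal D,Y)\to\fB_n(Z)$: replace each embedded disc by the nodal disc that labels it. This defines $\rho$, and $\rho\,\theta_*=\mathrm{id}$. All the maps used commute with permutations and with gluing at marked points.
\end{proof}

\subsubsection{Legs.}

\begin{lem}\label{lem:detect}
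If $t\in H^m(X\times BS^1,BS^1)$ is nonzero, then $\pi_*t(f,\psi)\neq0$ in $H^{m-2}(\fB_1(X))$.
\end{lem}

\begin{proof}
For $m\leq3$ use a map $S^m\to X$ detecting $t$, viewed as a family of based spheres. Let $m\geq4$. We may assume that $X$ has one $0$-cell and no $1$-cells. Put $Z=X\wedge ESO(2)_+$. Let $Z_j$ be the preimage of the $j$-skeleton of $Z/SO(2)=X\wedge BS^1_+$.

Choose a cellular cycle $c$ with $\langle t,c\rangle\neq0$, and lift it to $\Phi:(D^m,S^{m-1})\to(Z_m,Z_{m-1})$. The boundary $\partial\Phi$ is null-homologous in $Z_{m-1}/SO(2)$. Apply Proposition \ref{prop:abelian} to $Z_{m-1}$. The map $\theta$ factors through this quotient, and the Hurewicz map of $K$ is injective, so $\theta_*\partial\Phi=0$.

After replacing $c$ by a multiple, point ii shows that the boundary of the adjoint map $D^{m-2}\to\Omega^2Z_m$ contracts in $Y(Z_{m-1})$. We obtain a family of nodal discs over $S^{m-2}$, which we cap off. The contraction lies over the $(m-1)$-skeleton and does not contribute to the integral of $t$. That integral is therefore $\langle t,c\rangle$.
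\end{proof}

A \emph{leg} is a two-pointed curve with a map to $X$, whose nodes are based, whose first point is based and framed, and whose second point is free. Legs form a stack $\fL$. The value of $f$ and the tangent line at the free point give a map $e:\fL\to X\times BS^1$.

More generally, let $\fX$ be the stack of curves with based nodes, $k$ free marked points, and some further marked points which are based and possibly framed. It maps to $G=(X\times BS^1)^k$. The homotopy fibre $\fF$ is obtained by making the $k$ points based and framed.

\begin{lem}\label{lem:legs}
\
\begin{itemize}
\item[i.] The map $e$ is onto in homology.
\item[ii.] Attaching legs gives an equivalence $\fF\times\fL^k\to\fX\times_G\fL^k$.
\item[iii.] For $S\to G$ there is an isomorphism $H_*(S\times_G\fX)\cong H_*(S)\otimes H_*(\fF)$ of $H^*(S)$-modules, natural in $S$. In particular, $H^*(S)\to H^*(S\times_G\fX)$ has a left inverse natural in $S$.
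\end{itemize}
\end{lem}

\begin{proof}
For $C\in\fB_1(X)$ and $p\in C$, the curve $C[p]$ has based nodes. Attaching a constant sphere with a framed point at $p_1$ makes it a leg. By Lemma \ref{lem:detect}, these legs detect $H^*(X\times BS^1,BS^1)$. Constant legs with two components detect $H^*(BS^1)$. This proves i.

Point ii can be checked over one leg in each component of $\fL$. We choose a smooth sphere with $f=x_0$ near both marked points. Attaching it is an equivalence, with inverse given by a sphere in the opposite class.

For iii we argue as in the surjection lemma of \cite{LM}. By i and ii, the homology spectral sequence of a trivial fibration maps onto that of $\fX\to G$ at the second page. So the latter degenerates, and the Leray--Hirsch theorem applies.
\end{proof}

\subsubsection{Freeing the nodes.}
Let $\fN_n$ be the stack of curves with based nodes and free marked points. Let $\fN_{n,j}$ be the stack of $n$-pointed curves glued from $j+1$ such curves along $j$ ordered free nodes.

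\begin{lem}\label{lem:nodes}
A class on $\fM_n(X)$ that vanishes on $\fN_{n,j}$ for all $j\geq0$ is zero.
\end{lem}

\begin{proof}
We use the method of Atiyah and Bott \cite{AB}. Equip each node $\nu$ with a number $\lambda_\nu\in[0,1]$ and, if $\lambda_\nu>0$, with a path from $f(\nu)$ to $x_0$. These data vary continuously along the nodal locus. Scaling $\lambda$ to zero shows that they do not change the homotopy type of $\fM_n(X)$. Let $U_j$ be the open substack where at most $j$ nodes have $\lambda_\nu=0$. Then $U_0\simeq\fN_n$, and every family lies in some $U_j$.

Near the locus $U_j\setminus U_{j-1}$, each of the $j$ nodes has a plumbing parameter and a cone coordinate $\lambda_\nu$. Excision and the Thom isomorphism identify $H^{*+2j}(U_j,U_{j-1})$ with the permutation invariants in $H^*(\fN_{n,j},\fN')$. Here the pair $(\fN_{n,j},\fN')$ is the homotopy pull-back of $(X,x_0)^j$ under evaluation at the $j$ nodes. In these terms, pull-back to $\fN_{n,j}$ is the map to absolute cohomology, followed by multiplication by $\prod(-\psi'_\nu-\psi''_\nu)$.

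By Lemma \ref{lem:legs}.iii, the Leray--Hirsch theorem holds for $\fN_{n,j}\to(X\times BS^1\times BS^1)^j$. So both maps are injective. Hence a class that vanishes on $U_{j-1}$ and on $\fN_{n,j}$ vanishes on $U_j$.
\end{proof}

\subsection{The first order statement}\label{subsec:linear}
Fix the Frobenius algebra $A$, and let $\varpi(a_1,\dots,a_n)=\eta(a_1*\dots*a_n,1)$ be the theory concentrated in degree zero with $\cS=1$.

A \emph{cocycle} of degree $d\geq1$ is a symmetric system $\delta_n\in H^d(\fM_n(X))\otimes(A^*)^{\otimes n}$ that vanishes on families with $f\equiv x_0$ and satisfies the linearization of (T2):
\begin{equation}\label{eq:leibniz}
\gl^*\delta=(\delta\otimes\varpi+\varpi\otimes\delta)(\,\cdot\,,\eta^{-1}).
\end{equation}
A \emph{based cocycle} is defined in the same way on the stacks $\fB_n(X)$. The bundle $\omega_C(\sum p_i)$ restricts to the corresponding bundle on each piece of a glued curve. So every $t\in H^{d+2}(X\times BS^1,BS^1)\otimes A$ defines a cocycle
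$$\kappa_t(\mathbf a)=\pi_*\varpi\big(\mathbf a,t(f,\psi)\big).$$

\begin{prop}\label{prop:based}
If $\pi_2(X)$ is a finitely generated free abelian group, every based cocycle is of the form $\kappa_t$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:abelian} to $X\wedge ESO(2)_+$, so that $\theta$ is a map $X\times BS^1\to K$. If $\delta$ is a based cocycle for $X$, then $\rho^*\delta$ is one for $K$, and $\delta=\theta^*\rho^*\delta$. The pull-back by $\theta$ of a class $\kappa_t$ is again of this form. So we may assume $X=K$. A based map $f$ is now a class in $H^2(C,\Sigma;\Pi)\times\prod H^m(C,\Sigma;\Pi_m)$.

\

\noindent\underline{A. A difference equation.}
Given a section $p$ of $C^\circ\to S$ and a map $y:S\to\Omega^2K$, we can form $f+y[p]$. We claim that there is a universal class $c\in H^d(K\times\Omega^2K\times BS^1)\otimes A$ with
\begin{equation}\label{eq:hecke}
\delta(f+y[p])(\mathbf a)-\delta(f)(\mathbf a)=\varpi\big(\mathbf a,c(f(p),y,\psi_p)\big).
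\end{equation}
Regard $p$ as a free marked point, and pull the universal family back along $e:\fL\to K\times BS^1$. By Lemma \ref{lem:legs}.ii, we may then assume that $p$ lies on an attached leg $\ell$. By (\ref{eq:leibniz}), the left side becomes $\varpi(\mathbf a,\delta_1(\ell+y[p])-\delta_1(\ell))$, where $p$ is unmarked and $A^*\cong A$. The last argument is a class on $\fL\times\Omega^2K$. The natural left inverse in Lemma \ref{lem:legs}.iii now gives (\ref{eq:hecke}).

The value of $f+y[p]$ at $p$ is $f(p)-\psi_py$. The same lemma shows that (\ref{eq:hecke}) determines $c$, so
$$c(x,y+y',\psi)=c(x,y,\psi)+c(x-\psi y,y',\psi).$$
Put $F(y)=c(0,y,\psi)$. Then $F(y+y')-F(y)=c(-\psi y,y',\psi)$ is polynomial in $y$. Therefore $F$, which a priori is an arbitrary function of the lattice variables, is polynomial in all variables. Define $t(x,\psi)=-\psi F(-x/\psi)$, a Laurent polynomial in $\psi$ with $t(0,\psi)=0$. The identity
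\begin{equation}\label{eq:difference}
c(x,y,\psi)=\frac{t(x,\psi)-t(x-\psi y,\psi)}{\psi}
\end{equation}
holds after the substitution (\ref{eq:dense}) for $x$, so it holds.

Suppose $t$ had a pole with leading term $t_{-k}(x)\psi^{-k}$, $k\geq1$. The coefficient of $\psi^{-k}$ in (\ref{eq:difference}) shows that all derivatives of $t_{-k}$ vanish, so $t_{-k}=0$. Thus $t$ is a polynomial. It is uniquely determined on each finitely generated subgroup of $K$, so it is a class on $K\times BS^1$.

Since $[p]^2=-\psi_p[p]$, the class $c$ attached to $\kappa_t$ is the right side of (\ref{eq:difference}). Subtracting $\kappa_t$, we may assume that
\begin{equation}\label{eq:invariant}
\delta(f+y[p])=\delta(f)\qquad\text{for all } y \text{ and } p.
\end{equation}
It remains to show that this forces $\delta=0$.

\

\noindent\underline{B. The components of degree at least three.}
For a given family, these components of $f$ come from a map to $SP^\infty(\Sigma^2D)$, where $D$ is a finite wedge of spheres of positive dimension. By Poincar\'e duality and the Dold--Thom theorem, the map
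$$SP^\infty(C^\circ_+\wedge D)\to Map_c\big(C^\circ,SP^\infty(\Sigma^2D)\big),\qquad\{(q_i,y_i)\}\mapsto\sum y_i[q_i],$$
is an equivalence for each curve. By (F), it induces a homology equivalence of the corresponding stacks.

Filter the symmetric product by the number $k$ of points. Let $\fX_k$ be the stack in which the curve carries $k$ ordered, not necessarily distinct, points of $C^\circ$. The $k$-th quotient of the filtration has homology $\rH_*(\fX_{k+}\wedge D^{\wedge k})_{S_k}$, and $H_*(\fX_k\times D^k)$ maps onto it. So the homology is spanned by families with $f=f_2+\sum y_i[q_i]$, where $f_2\in H^2(C,\Sigma;\Pi)$ and the $q_i$ are sections of $C^\circ$. By (\ref{eq:invariant}), $\delta(f)=\delta(f_2)$.

\

\noindent\underline{C. Expansions.}
For $p\in C$, let $C\langle p\rangle$ be $C[p]$ with the new point unmarked. We call it an \emph{expansion} of $C$. It carries $p$ as a point of $C\langle p\rangle^\circ$. We claim that $\delta(C\langle p\rangle)=\pi^*\delta(C)$ on the universal curve over $\fB_n(K)$.

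The difference vanishes for $p\notin\Sigma$, so it is a Gysin image from $\Sigma$. Its restriction to $\Sigma$ vanishes by (\ref{eq:leibniz}), because $\delta$ is zero on the inserted constant sphere. The normal bundles of the components of $\Sigma$ have Euler classes $-\psi_i$ and $\psi'\psi''$. These are not zero divisors, by Lemma \ref{lem:legs}.iii. The claim follows.

\

\noindent\underline{D. The component of degree two.}
As $\Pi$ is free, it suffices to show that $\delta(f+\gamma\xi)=\delta(f)$ for $\gamma\in\Pi$ and $\xi\in H^2(C,\Sigma;\Z)$. By Lemma \ref{lem:pol}, we may assume that the family of curves is pulled back from a component $V$ of $V_N$.

We first produce sections as in de Jong's work \cite{dJ}. Through each point of $C_v^\circ$ there passes an irreducible multisection that is \'etale over $V$ at this point. By quasi-compactness, finitely many multisections meet every component of every fibre at such a point. Pass to a proper, generically finite surjection $V'\to V$ over which their dominant components become sections $s_1,\dots,s_k$. Every component of every fibre then contains some $s_i$ in its part $C^\circ$.

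The $k$-fold iterated expansions of the fibres are parametrized by a variety proper over $V'$, and the $s_i$ define a rational section of it. After a further modification, this section is regular and $V'$ is smooth. Since $V$ is smooth as well, $V'\to V$ has a transfer that commutes with base change. So $S\times_VV'\to S$ is a cover.

By step C we may therefore replace $C$ by an iterated expansion, on which the $s_i$ are sections of $C^\circ$ meeting every component of every fibre. The new components are included, because each contains the section that created it.

For $l$ large, the degree of $\xi'=\xi+l\sum[s_i]$ on every component is at least its number of special points. By (\ref{eq:divisor}), $\xi'$ is the class of a fibrewise holomorphic line bundle with a trivialization along $\Sigma$. On each fibre it has a holomorphic section equal to $1$ on $\Sigma$. This section extends to nearby fibres because $H^1$ vanishes. A partition of unity on the base gives a fibrewise holomorphic section with positive real part on $\Sigma$. Its zeros form a family of effective divisors in $C^\circ$ representing $\xi'$.

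Ordering the zeros is a cover, since the base is the quotient of the new base by a symmetric group. On this cover $\xi=\sum[q_j]-l\sum[s_i]$ for sections $q_j$ of $C^\circ$, and (\ref{eq:invariant}) applies. We conclude that $\delta(f)=\delta(0)=0$.
\end{proof}

\begin{prop}\label{prop:linear}
Let $X$ be as in Theorem \ref{thm:main}. Every cocycle $\delta$ of degree $d$ that satisfies {\rm(T3)} equals $r\cdot\varpi+\kappa_\sigma$, for a unique $r$ of degree $d$ with $r(z)+r^*(-z)=0$ and coefficients in $\rH^*(X)\otimes\End(A)$, and a unique $\sigma\in H^{d+2}(X)\otimes A$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:based}, there is $t$ such that the cocycle $\epsilon=\delta-\kappa_t$ vanishes on all $\fB_n(X)$. Apply Lemma \ref{lem:legs}.ii to $\fX=\fL$. Together with (\ref{eq:leibniz}), it shows that the two pull-backs of $\epsilon|_\fL$ to $\fL\times_{X\times BS^1}\fL$ agree. By point iii of that lemma, $\epsilon|_\fL$ comes from $X\times BS^1$. Write it as $\eta(a,r(\psi)b)$, where $b$ is the insertion at the free point. Constant legs show that $r$ has coefficients in $\rH^*(X)$.

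Attaching legs at all marked points, we find in the same way that
\begin{equation}\label{eq:onN}
\epsilon(\mathbf a)=\sum_i\varpi(\dots,r(\psi_i)a_i,\dots)\qquad\text{on }\fN_n.
\end{equation}
On constant maps from smooth two-pointed spheres, (\ref{eq:leibniz}) gives $\epsilon=2\epsilon$, so $\epsilon=0$. Since $\psi_1=-\psi_2$ there, we get $r(z)+r^*(-z)=0$.

The cocycle $\epsilon_r=r\cdot\varpi+\kappa_{zr(z)1}$ consists of the first and last terms of (\ref{eq:r}). The last term vanishes when the nodes are based, so $\epsilon_r$ also satisfies (\ref{eq:onN}). By (\ref{eq:leibniz}), $\epsilon-\epsilon_r$ vanishes on every $\fN_{n,j}$. It is zero by Lemma \ref{lem:nodes}. Thus
$$\delta=r\cdot\varpi+\kappa_{\sigma+zv(z)}$$
for some $\sigma\in\rH^*(X)\otimes A$ and $v\in\rH^*(X)\otimes A[z]$.

The cocycles $\delta$, $r\cdot\varpi$ and $\kappa_\sigma$ satisfy (T3), so $\kappa_{zv}$ does too. On the other hand, on $\fC_1(X)$ we have
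$$\kappa_{zv}(a,1)-\pi^*\kappa_{zv}(a)=\eta\big(a,v(f,\psi)\big).$$
Lemma \ref{lem:detect} now gives $v=0$.

For uniqueness, suppose $r\cdot\varpi+\kappa_\sigma=0$. Restricting to $\fB_1(X)$ and using Lemma \ref{lem:detect}, we get $\sigma-zr(z)1=0$. So $\sigma=0$ and $\epsilon_r=0$. Restricting to $\fL$ gives $r=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}
We start with point i. By Lemma \ref{lem:legs}.i, there is a family of legs over a closed manifold $S$ whose evaluation map $e:S\to X$ is onto in homology. The first marked point is based. So by fibrewise Poincar\'e duality, $\Omega^P_2$ defines a map $H^*(M)\to H^*(e^*P)$. Its restriction to a fibre is quantum multiplication by a Seidel element, which is invertible. Thus the Serre spectral sequence of $e^*P$ degenerates. As in Lemma \ref{lem:legs}.iii, so does that of $P$.

Choose a graded Leray--Hirsch isomorphism. The fibrewise pairing takes the form $\eta((1+\nu)\,\cdot,\cdot)$, where $\nu\in\rH^*(X)\otimes\End(A)$ is self-adjoint and nilpotent. Composing with $(1+\nu)^{-1/2}$ gives the required isometry. It preserves $1$ for degree reasons. By \S\ref{subsubsec:geom}, $\Omega^P$ is now a theory over $X$. Point ii is a special case of the following classification.

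\begin{thm}\label{thm:class}
Let $X$ be as in Theorem \ref{thm:main}, and let $\Omega$ be any theory over $X$. Define $\Omega^0(C,f)=\Omega(C,x_0)$. For each choice of $\log\cS$ there are unique $\sigma$ and $r$, as in Theorem \ref{thm:main}, with $T_\sigma\Omega=e^r\cdot\Omega^0$.
\end{thm}

\begin{proof}
A logarithm exists because $\pi_2(X)$ is free and the exponential of the finite-dimensional commutative algebra $A^{ev}$ is onto its units. Start with $\sigma=-\log\cS$ and $r=0$. By Lemma \ref{lem:conv}, both $T_\sigma\Omega$ and $\Omega^0$ equal $\varpi$ in degree zero.

Suppose that $\Omega'=e^{-r}\cdot T_\sigma\Omega$ agrees with $\Omega^0$ in degrees less than $d$, and let $\delta$ be the part of degree $d$ of $\Omega'-\Omega^0$. Subtracting the identities (T2) for the two theories gives (\ref{eq:leibniz}). Both operations are trivial on families with $f\equiv x_0$, so $\delta$ vanishes there. Thus $\delta$ is an even cocycle satisfying (T3).

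By Proposition \ref{prop:linear}, $\delta=r'\cdot\varpi+\kappa_{\sigma'}$. Replace $(\sigma,r)$ by $(\sigma-\sigma',r+r')$. This leaves $\Omega'$ unchanged in degrees less than $d$ and subtracts $\delta$ in degree $d$. The process converges degree by degree, which proves existence. Uniqueness follows from that in Proposition \ref{prop:linear}, applied in the first degree where two solutions differ.
\end{proof}

\subsection{The Corollary \ref{cor:main}: from section counts to quantum cohomology}\label{subsec:cor}
The space $BHam(M)$ is simply connected. So the classifying map of $P$ extends over finitely many $2$-cells attached to $B$ to kill $\pi_1(B)$. This adds a free summand to $H_2$. By hypothesis, the map extends further over $3$-cells that kill the torsion. Hence $P$ is pulled back from a complex $X$ as in Theorem \ref{thm:main}. We pull $\sigma$ and $r$ back to $B$, and identify $H^*(P)$ with $H=H^*(B)\otimes A$.

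For a theory $\Omega$ over $X$ and $\mathbf t\in H[[z]]$, put
$$F_\Omega(\mathbf t)=\sum_{\beta,\,n\geq1}\frac{Q^\beta}{n!}\int_{[\Mbar_{0,n}(B,\beta)]^{\vir}}\Omega_n\big(\mathbf t(\psi_1),\dots,\mathbf t(\psi_n)\big).$$
This is a formal function of $\mathbf t$. It may also be expanded around any point of $zH^{\geq2}(B)\otimes A[[z]]$, since such an insertion has degree greater than the dimension it adds. By (\ref{eq:product}) and the forgetful property, the third derivatives of $F_{T_\sigma\Omega^P}$ along $H$ define the quantum product of $P$ at $\sigma+\tau$. This product converges by Lemma \ref{lem:conv}. In the same way, $F_{\Omega^M}$ defines the quantum product of $B\times M$.

The axioms, together with the splitting and forgetful properties for $B$, give the string equation, the dilaton equation and the topological recursion relations for $F_\Omega$, up to an irrelevant constant term. Let $\mathcal L_\Omega\subset H((z))$ be the graph of $dF_\Omega$ in the coordinate $\mathbf t-z1$. By Givental's theorem \cite[Theorem 1]{Giv}, these equations say that $\mathcal L_\Omega$ is a Lagrangian cone, each of whose tangent spaces $T$ is tangent to it exactly along $zT$. Consequently the tangent spaces are parametrized bijectively by $\tau\in H$. They have the form $U_\tau H[[z]]$, where $U_\tau=1+O(z^{-1})$ is symplectic and
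$$-z\,\partial_aU_\tau=U_\tau\circ(a\,*_\tau).$$

Now integrate (\ref{eq:r}) over $[\Mbar_{0,n}(B,\beta)]^{\vir}$. The first two terms give the derivative of $F_\Omega$ in the direction $r(z)(\mathbf t-z1)$. By the splitting property, the last term gives a quadratic expression in $dF_\Omega$. Together they form the Hamilton--Jacobi equation of the linear symplectic vector field $-r(z)$ on $H((z))$. Therefore (\ref{eq:main}) implies
$$\mathcal L_{T_\sigma\Omega^P}=e^{-r(z)}\mathcal L_{\Omega^M}.$$

So $e^{-r}$ takes the tangent space with parameter $\tau$ to a tangent space with some parameter $\varphi(\tau)$. The inverse of $\varphi$ is obtained from $e^{r}$. At $Q=0$ both spaces with parameter $0$ equal $H[[z]]$, so $\varphi(0)\equiv0$. The operator
$$\Gamma=\big(U^P_{\varphi(\tau)}\big)^{-1}e^{-r}\,U^{B\times M}_\tau$$
is an invertible power series in $z$. It is symplectic, and
$$\Gamma\circ(z\partial_a-a\,*)=\big(z\partial_a-(\partial_a\varphi)\,*\big)\circ\Gamma .$$
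This is the isomorphism of quantum connections. At $z=0$ it reads $\Gamma_0(a*b)=d\varphi(a)*\Gamma_0(b)$. Thus conjugation by $\Gamma_0$ takes multiplication by $a$ to multiplication by $d\varphi(a)$, and $d\varphi$ is an isomorphism of algebras. The last assertion of the corollary follows by setting $\tau=0$ and applying the K\"unneth formula of \cite{HS}. \qed

\section{Some examples.}\label{sec:examples}

\subsection{The class $\sigma$ on homotopy groups.}
By uniqueness, $\sigma$ and $r$ are natural under pull-back, once the isometry and the logarithm are chosen. Let $X=S^m$ with $m\geq3$, and evaluate (\ref{eq:main}) on the family of based spheres over $S^{m-2}$ that sweeps out $X$. All three terms of (\ref{eq:r}) vanish on this family. Hence $-\sigma([S^m])\in A$ is the count of holomorphic sections over it, which is Savelyev's higher Seidel invariant \cite{Sav}. So a single class $\sigma$ contains the logarithm of Seidel's representation together with its higher analogues.

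\subsection{Projective bundles.}
Let $M=\C P^{k-1}$ and $q=1$, so that $A=\C[h]/(h^k-1)$. For $P=\mathbb P(E)$ the monodromy is $c_1(E)$ modulo $k$, which vanishes on torsion. We have $\cS(\beta)=h^{\pm c_1(E)\cdot\beta}$, the sign depending on conventions. On the factor of $A$ where $h$ is the root of unity $\zeta$, the class $\sigma$ thus begins by rescaling $Q^\beta$ by $\zeta^{\mp c_1(E)\cdot\beta}$. These are the $k$ branches of the factor $q^{-c_1(E)\cdot\beta/k}$ in the decomposition theorem of Iritani and Koto \cite{IK}.

\subsection{A fibration without a compact structure group.}
Let $B$ be a projective K3 surface, and let $P$ be the blow-up of $B\times B$ along the diagonal. The first projection makes $P$ a symplectic fibration whose fibre $M$ is the blow-up of $B$ at a point. It is Hamiltonian because the base and the fibre are simply connected.

The vertical first Chern class is minus the exceptional divisor, and its fourth power is $\pm c_2(B)\neq0$. So the fibration is nontrivial. As $M$ is neither rational nor ruled, it has no nontrivial Hamiltonian circle action. The structure group therefore does not reduce to any compact Lie group. Corollary \ref{cor:main} applies nevertheless, and identifies the big quantum cohomology of $P$, after a change of variables, with that of $B\times M$.

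\end{document}
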